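\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem*{main}{Main Theorem}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hecke}{Hecke}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inst}{inst}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\Fq{{\mathbb F}_q}
\def\Fbar{\overline{\mathbb F}_q}
\def\bA{{\mathbb A}}
\def\bP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cV{{\mathcal V}}
\def\cI{{\mathcal I}}
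\def\sA{{\mathsf A}}
\def\sE{{\mathsf E}}
\def\sG{{\mathsf G}}
\def\sK{{\mathsf K}}
\def\sP{{\mathsf P}}
\def\tB{\widetilde B}
\def\tF{\widetilde F}
\def\pD{{}^p\!D}
\def\pH{{}^p\!H}
\def\cHom{{\mathcal H}om}
\def\quot{\mathit{quot}}
\def\pr{\mathit{pr}}

\begin{document}

\title[Equidistribution of newforms on $\GL_3$]{Hecke eigensheaves and quantum
unique ergodicity for newforms on $\GL_3$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum unique ergodicity, with a power saving in the level, for
newforms of squarefree level on $\GL_3$ over a function field whose field of
constants is large in terms of the genus. No triple product formula is known for
this group. In its place we prove a vanishing theorem for the cohomology of the
tensor product of a ramified Hecke eigensheaf, its dual and a test sheaf. The
range of vanishing grows linearly with the number of ramified points.
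\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

We begin by recalling how cusp forms are related to sheaves, and which question
about cusp forms we want to answer.

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over
$\Fq$. In Weil's dictionary an automorphic form for $\GL_n$ is a function of a
vector bundle on $C$ with a level structure. Lafforgue \cite{Laf} attaches to a
cuspidal Hecke eigenform an irreducible local system on an open part of $C$. If
there is no ramification, the form is the trace function of a perverse sheaf on
the stack of bundles, its Hecke eigensheaf. This is due to Drinfeld \cite{D1} in
rank two, and to Frenkel, Gaitsgory and Vilonen \cite{FGV,Ga}, following Laumon
\cite{Lau}, in general. For indecomposable unipotent ramification, eigensheaves
on stacks of parabolic bundles were constructed by Drinfeld \cite{D2} in rank two
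and by Heinloth \cite{H} in rank at most three. Further tamely ramified cases are
treated in \cite{Fa,OA}.

One would like to use these sheaves to prove statements about cusp forms which
are otherwise out of reach, as Sawin \cite{Sa} did for sup-norms on $\GL_2$. Here
we study the distribution of the mass $|\varphi|^2$ of a newform $\varphi$.
Quantum unique ergodicity is the assertion that this mass becomes uniformly
distributed, for every sequence of forms of growing eigenvalue, weight or level.
For $\GL_2$ over $\mathbb Q$ the first two aspects are the subject of
\cite{Li,HS}. The level aspect was conjectured by Kowalski, Michel and VanderKam
\cite{KMV} and proved by Nelson \cite{Ne} and by Nelson, Pitale and Saha
\cite{NPS}; see \cite{Hu} for recent effective results. For $\GL_2$ the triple
product formula \cite{Ic} reduces the problem to bounds for central $L$-values,
and over a function field Deligne's theorem \cite{De} supplies these. For $\GL_3$
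the local trilinear forms are not unique and no such formula is known. Ergodic
methods apply to certain compact quotients in higher rank \cite{SV}, but they
concern the eigenvalue aspect and give no rate.

Let $\pi$ be a unitary cuspidal representation of $\GL_3(\bA)$ with unramified
central character, whose conductor is a reduced divisor $S$ of degree $d$. Its
newform $\varphi$ is a function of a bundle $M$ of rank three together with a
line $l\subset M|_S$. On the set $\Bun^j(\Fq)$ of bundles of rank three and
degree $j$ we have two probability measures:
$$\nu(M)\ \propto\ \frac1{|\Aut M|},\qquad
\nu_\pi(M)\ \propto\ \frac1{|\Aut M|}\sum_{l}|\varphi(M,l)|^2 .$$
Write $\inst(M)=\mu_{\max}(M)-\mu_{\min}(M)$ for the difference of the extreme
Harder--Narasimhan slopes. This measures how far $M$ lies in the cusp.

\begin{main}
For every $g$ there are $\delta>0$, $q_0$ and $d_0$ with the following property.
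If $q\geq q_0$ and $d\geq d_0$, then for every $\pi$ as above and every $j$
$$\sum_{M\in\Bun^j(\Fq)}|\nu_\pi(M)-\nu(M)|\ \leq\ q^{-\delta d}.$$
Moreover $|\nu_\pi(M)/\nu(M)-1|\leq q^{-\delta d}$ whenever
$\inst(M)\leq\delta d$.
\end{main}

The field $\Fq$ stays fixed as the level grows, its characteristic is arbitrary,
and there is no exceptional set of forms. In particular the triple product period
$\sum_Mf(M)\nu_\pi(M)$ is at most $q^{-\delta d}\|f\|_\infty$ for every
unramified cusp form $f$. We know of no earlier result of this kind for
squarefree level on $\GL_n$ with $n>2$.

The geometric statement behind this is Theorem \ref{vanishing}. It says that if
$\sA$ is the eigensheaf of $\pi$ and $\theta$ is a sheaf of mean zero on $\Bun$,
then $\sA\otimes\mathbb D\sA\otimes\theta$ has no compactly supported cohomology
in its top $cd$ degrees. The strategy is as follows. A class in these degrees
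would make $\sA$ appear in negative perverse degree after a small number of Hecke
functors has been applied to $\cHom(\theta,\sA)$. This can be tested over a
single bundle far out in the cusp. There the stalks of the dual of $\theta$ lie
in high degrees, whereas $\sA$ is still present in the lowest possible degree. So
we would have a contradiction if $\sA$ were locally acyclic over $\Bun$. It is
not, but we show that the error consists of sheaves which are too degenerate to
account for $\sA$.

Several ideas come from earlier work. The Hecke functors at the ramified points
are Heinloth's. Deducing statements on sheaves from Lafforgue's theorem and
purity goes back to \cite{FGV}, and the exactness of an averaging functor on a
quotient category is the theme of \cite{Ga}. The compactified diagonal of
Section \ref{sec-acyclic} is a version of Drinfeld's (see \cite{Sc}), and our use
of it was suggested by the duality theorem of \cite{AG}. Sawin and Templier
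\cite{ST} also control a single form through all extensions of the constant
field. The method for bounding Betti numbers is that of Katz \cite{K2}.

The rank and the shape of the level are used in an essential way in Proposition
\ref{acyclic}. Our proof of it does not cover $\GL_n$ for $n\geq4$, nor the
Steinberg level of \cite{H}.

The article is organized as follows. In Section \ref{sec-mass} we estimate the
mass of a newform in the cusp by means of Whittaker functions. In Section
\ref{sec-sheaf} we construct $\sA$ and formulate the vanishing theorem. Sections
\ref{sec-acyclic} and \ref{sec-test} contain the two geometric inputs, which are
combined in Section \ref{sec-proof}. In the last two sections we bound Betti
numbers and deduce the Main Theorem.

\setcounter{section}{-1}
\section{Notation and preliminaries}

\subsection{Constants and bundles}
We write $k$ for a finite extension of $\Fq$ and $Q$ for its cardinality.
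Constants implied by $O(\ )$, and the positive constants $c,c_1,\dots$, depend
\emph{only on $g$}. We always assume that $d$ is large in terms of $g$. In
contrast, $\ll$ and $o(1)$ refer to $Q\to\infty$, and may depend on $C$, $S$,
$\pi$ and the sheaves under consideration.

Let $\Bun$ be the stack of bundles of rank three and $\mu(M)$ the slope of $M$. A
subbundle of rank $r\in\{1,2\}$ has degree at most $r\mu(M)+\frac23\inst(M)$, and
a quotient of rank $r$ has degree at least $r\mu(M)-\frac23\inst(M)$. A
modification of length one changes $\inst$ by at most one, and
$\dim\Aut M=O(\inst(M)+1)$. Let $B$ be the stack of pairs $y=(M,l)$, let
$\beta:B\to\Bun$ be the projection and $F_M$ its fibre. An upper index denotes
the degree of $M$. Put $U=C-S$.

\subsection{Sheaves}
We identify $\Ql$ with $\mathbb C$. All complexes are mixed and defined over some
finite field, and all functors are derived. Isomorphisms and cohomology groups
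are understood over $\Fbar$. A \emph{constituent} of a complex is a simple
perverse sheaf which occurs in its perverse cohomology over some open substack of
finite type. In inner products a point $y$ has weight $1/|\Aut y|$. We use the
following standard facts \cite{BBD,De,Su}.
\begin{itemize}
\item[(F1)] On our stacks of finite type, pure complexes are sums of shifted
simple perverse sheaves. The trace functions of non-isomorphic simple perverse
sheaves of weight $0$ are orthonormal up to $o(1)$. So finitely many of them are
linearly independent for large $k$, and a pure complex is determined by its trace
functions over the large fields.
\item[(F2)] Let $f$ be smooth with connected fibres of dimension $m$. A
subquotient of a perverse pull-back under $f$ is a pull-back. For simple $\sP$,
the complexes $f_!\sP$ and $f_*\sP$ reach the extreme perverse degrees $m$ and
$-m$, respectively, only if $\sP$ is a pull-back.
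\item[(F3)] For a map $f:X\to X'$ of smooth stacks, $f^*[\dim X-\dim X']$ is left
exact for the perverse $t$-structure. For a map of varieties, a complex whose
restrictions to all closed fibres lie in $\pD^{\geq w}$ lies in $\pD^{\geq w}$.
(Stratify the base by affine strata and use generic base change.)
\end{itemize}

\subsection{The local system}
For $x\in U(k)$ put $T_xf(M,l)=\sum f(M',l)$, the sum being over $M'\subset M$
with quotient $k(x)$. After an unramified twist of $\pi$, Lafforgue's theorem
gives a local system $\sE$ of rank three and weight $0$ on $U$, with trace
function $\lambda$, such that $T_x\varphi=Q\lambda(x)\varphi$. Its monodromy at
each point of $S$ is unipotent, with Jordan blocks of sizes $2$ and $1$. Hence
$\sE$ does not become a sum of characters on any finite covering. So $\sE$ is
geometrically irreducible, and for every $k$ the base change $\pi_k$ is cuspidal
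and not isomorphic to a nontrivial twist of itself. We denote its newform again
by $\varphi$. The restrictions $\varphi^j$ to the $B^j(k)$ therefore all have the
same norm, and the fibres of $\det:\Bun^j(k)\to\Pic^j(k)$ all have the same
$\nu_{\pi_k}$-measure.

\subsection{Hecke functors}
Regard a point of $B$ as a bundle with a two-step parabolic structure. Let
$\Coh^{\underline1}$ be Heinloth's stack of parabolic torsion sheaves of degree
one in each step, and let $\Hecke$ classify inclusions $y'\subset y$ with
quotient in $\Coh^{\underline1}$. The maps $h_s,h_b:\Hecke\to B$ to the small and
the big bundle are projective. The maps $(h_s,\quot)$ and $(h_b,\quot)$ to
$B\times\Coh^{\underline1}$ are smooth. (See \cite[\S\S2.6, 6.3]{H}; passing to
dual bundles exchanges $h_s$ and $h_b$.) A complex $\sK$ on $\Coh^{\underline1}$
defines a functor
$$T_\sK\sG=h_{b*}(h_s^*\sG\otimes\quot^*\sK)[3](\tfrac32),$$
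and, with $h_s$ and $h_b$ exchanged, its transpose $T^t_\sK$. If $\sK$ is pure,
both preserve purity. Over $U$ we also have the usual functor
$$H\sG=(h_b,\mathrm{supp})_*h_s^*\sG[3](\tfrac32)\in D(B\times U)$$
and its transpose $H^t$. The trace function of $H\sG$ is $-Q^{-3/2}T_x\tr_\sG$.
With $\pr:B\times U\to B$ put
$$T_!\sG=\pr_!(H\sG\otimes\sE^\vee),\qquad T_*\sG=\pr_*(H\sG\otimes\sE^\vee).$$
By smooth base change and the K\"unneth formula these are the functors $T_\sK$
for the $!$-extension and the $*$-extension of $\sE^\vee$ to
$\Coh^{\underline1}$.

\subsection{A projector}
Let $U^\circ\subset U$ be open and nonempty. Let $\cL^n$ be Laumon's sheaf for
$\sE^\vee$ on the stack of torsion sheaves of length $n$ on $U^\circ$ \cite{Lau}.
It is the $S_n$-invariant part of the direct image of $(\sE^\vee)^{\boxtimes n}$
from the stack of complete flags, and it is perverse up to a shift. It defines an
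averaging functor $\Av^n$. For $U^\circ=U$ this is, up to shift and twist, a
direct summand of $T_!^n$.

\begin{lemma}\label{projector}
Let $n>9(2g+\deg(C-U^\circ))$. For $y\in B^j(k)$ and $y'\in B^{j+n}(k)$ we have
$$\sum_{\gamma:y\to y'}\tr_{\cL^n}(\operatorname{coker}\gamma)
=Q^{2n}P_k\,\frac{\overline{\varphi(y)}\varphi(y')}{\|\varphi^j\|^2}.$$
Here $\gamma$ runs over the maps which are isomorphisms outside $U^\circ$, and
$P_k=\det(1-Q^{-1}\mathrm{Frob}_k\mid H^1_c(U^\circ,\sE^\vee\otimes\sE))\neq0$.
\end{lemma}
\begin{proof}
The left side is the kernel of $\Av^n$. On an automorphic representation with
parameter $\sE'$ this operator acts by $Q^n$ times the $n$-th coefficient of
$L(U^\circ,\sE^\vee\otimes\sE',u)$; this is the local computation used in
\cite{FGV} to prove the vanishing conjecture over finite fields. All $\sE'$ which
occur in $L^2(B(k))$ are tame. Unless $\sE'$ is geometrically isomorphic to
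$\sE$, the $L$-function is therefore a polynomial of degree less than $n$. For
$\sE'=\sE$ its denominator is $1-Qu$ and its $n$-th coefficient is $Q^nP_k$.
\end{proof}

\section{The mass of a newform in the cusp}\label{sec-mass}

We need to know that little mass lies in the cusp, but also that some of it does.

\begin{prop}\label{mass}
Let $v\neq0$ be a factorizable vector in $\pi_k$ which is fixed by the principal
congruence subgroup of level $S$. Let $\nu_v$ be the probability measure on
$\Bun^j(k)$ obtained by pushing forward $|v|^2$. Then, uniformly in $v$:
\begin{enumerate}
\item $\nu_v(\inst\geq\tau)\ll Q^{-\tau+O(1)}$ for all $\tau\geq0$.
\item If the points of $S$ are rational over $k$, and $R\leq d/4$ is an integer
which is large in terms of $g$, then $\nu_v(R/2\leq\inst\leq12R)\gg Q^{-O(R)}$.
\end{enumerate}
\end{prop}
\begin{proof}
For a line bundle $L$ consider the $\nu_v$-average of $|\Hom(L,M)|-1$. As $|v|$
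is invariant under the centre, it depends only on $\chi=\chi(M\otimes L^{-1})$.
Call it $a_\chi$. The number of nonzero sections is an incomplete mirabolic
Eisenstein series, so the Rankin--Selberg unfolding gives
$$\sum_\chi a_\chi u^\chi=\mathrm{const}\cdot u^{\chi_0}\,
L(U,\sE^\vee\otimes\sE,u)\prod_{x\in S}I_x(u),$$
$$I_x(Q^{-s})=\int_{N\backslash\GL_3}|W_x(h)|^2\,
\mathbf 1_{\cO_x^3}\big((0,0,1)h\big)\,|\det h|^s\,dh .$$
Here $W_x$ is the local Whittaker function of $v$ for an unramified additive
character, and $\chi_0=O(1)$ accounts for the canonical divisor. The Laurent
series $I_x$ has nonnegative coefficients. So $I_x(z/Q)/I_x(1/Q)$ is the
generating function of an integer-valued random variable $X_x$. Take these to be
independent. By Deligne's theorem the $m$-th coefficient of the $L$-function is
$Q^m(1+o(1))$, uniformly in $m\geq0$. By Riemann--Roch $a_\chi=Q^\chi-1$ for
large $\chi$, which determines the constant. Thus, uniformly in $\chi$,
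\begin{equation}\label{siegel}
a_\chi=(1+o(1))\,Q^\chi\,
\mathrm{Prob}\Big(\sum_xX_x\leq\chi-\chi_0\Big).
\end{equation}

Put $s(M)=\mu_{\max}(M)-\mu(M)$, so that $s\leq\inst\leq3s$. If $s(M)\geq\sigma$,
every $L$ of degree at most $\mu(M)+\sigma-g$ has a nonzero map to $M$. Hence
$\nu_v(s\geq\sigma)\ll Q^{-3\sigma+O(1)}$, which proves (1).

For (2) we show that $X_x\leq-1$ with probability $1-o(1)$. As $W_x$ is invariant
under the first congruence subgroup, it vanishes on
$\mathrm{diag}(\varpi^{m_1},\varpi^{m_2},\varpi^{m_3})\GL_3(\cO_x)$ unless
$m_i\geq m_{i+1}-1$. So all exponents in $I_x$ are at least $-3$. The same then
holds for the Laurent polynomial $J_x=I_x/L(\pi_x\times\tilde\pi_x,u)$, and for
its analogue $\tilde J_x$ for the dual Whittaker function. The conductor of
$\pi_x\times\tilde\pi_x$ is $4$, so the local functional equation
\cite[2.7]{JPSS} reads $\tilde J_x(1/Qu)=\mathrm{const}\cdot u^4J_x(u)$. Thus the
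exponents of $J_x$ lie in $[-3,-1]$. Since $\pi_x$ is tempered, the inverse roots
of the local $L$-factor have absolute value at most one. It follows that
$\mathrm{Prob}(X_x\geq0)\ll1/Q$.

Therefore $a_\chi=(1+o(1))Q^\chi$ for $\chi\geq\chi_0-d$. Choose $L$ with
$-3R-2\leq\chi\leq-3R$. If $\Hom(L,M)\neq0$, then $s(M)\geq R/2$. Since
$M\otimes L^{-1}$ has negative slope, $\dim\Hom(L,M)\leq2s(M)+2$. So the bundles
with $s>4R$ contribute $\ll Q^{-4R+O(1)}$ to $a_\chi$, which is $o(a_\chi)$. The
others have at most $Q^{8R+2}$ sections, and (2) follows.
\end{proof}

For the measure $\nu$, Siegel's mean value formula gives $a_\chi=Q^\chi$ exactly.
So for every $k$
\begin{equation}\label{tail}
\nu(\inst\geq\tau)\leq Q^{-\tau+O(1)}.
\end{equation}

\section{The Hecke eigensheaf of a newform}\label{sec-sheaf}

The ramification of $\sE$ is not indecomposable, so \cite{H} does not provide the
sheaf we need. We obtain it from the spectral decomposition, together with an
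exactness property of $H$ which is needed in Section \ref{sec-proof}. Until the
end of that section the points of $S$ are rational over $k$, unless we say
otherwise. Fix $x_0\in S$ and put $S'=S-x_0$.

\subsection{Old sheaves}
For each $x\in S$, forgetting $l_x$ makes $B$ a $\bP^2$-bundle over the stack of
level $S-x$. At $x_0$ we also use a second such map, which replaces $M$ by
$M_l=\ker(M\to M_{x_0}/l_{x_0})$. We call these $d+1$ maps the \emph{degeneracy
maps}. A simple perverse sheaf is \emph{old} if it is a pull-back under one of
them, and \emph{new} otherwise. A complex is old if all its constituents are. We
use the same words on $B\times U$.

Let $\tB\to B$ be the $\bP^1$-bundle of planes
$l_{x_0}\subset p\subset M_{x_0}$, and put $N=\ker(M\to M_{x_0}/p)$. The chain
$N\subset M\subset M_l(x_0)\subset N(x_0)$ identifies $\tB$ with the stack of
bundles $N$ with a complete flag at $x_0$ and with lines at $S'$. Let $\tF_N$ be
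the fibre over $N$. On $\tB$ and on $\tF_N$ we define old sheaves by the $d+1$
maps which forget one step of the flag or one of the lines. Old sheaves on $B$
pull back to old sheaves on $\tB$, and these restrict to old complexes on
$\tF_N$. The last property is the reason for introducing $\tB$. The functors $H$,
$T_!$ and $T_*$ make sense on $\tB$ too, and they preserve old complexes.

Let $e$ be the orthogonal projection which kills, on each $\tF_N(k)$, the
functions pulled back under the $d+1$ forgetful maps. It commutes with the $T_x$.
We normalize the measure on $\tB(k)$ so that pull-back from $B(k)$ is an
isometry. If $p_0,\dots,p_d$ denote the averages along the degeneracy maps, then
for a function $f$ on $B(k)$
\begin{equation}\label{almost}
\|(1-e)f\|\ll\sum_i\|p_if\|+Q^{-1/2}\|f\| .
\end{equation}
Indeed, on the flags of $k^3$ the product of the two averaging projections $a,a'$
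differs from the projection to the constants by an operator of norm
$Q^{1/2}/(Q+1)$. Applied to the flags of $N$, this bounds the contribution of
$x_0$ by $\|af\|+\|a'f\|$. Applied to the flags of $M$ and of $M_l$, it bounds
these two terms.

Put $\mathbf T=Q^{-3/2}\sum_{x\in U(k)}\overline{\lambda(x)}T_x$ and
$\varepsilon^j=e\varphi^j/\|e\varphi^j\|$. All $p_i$ kill $\varphi$, so
$e\varphi^j\neq0$ for large $k$.

\begin{lemma}\label{spectrum}
On the image of $e$ we have $\|T_x\|\leq3Q$. We have
$\mathbf T\varepsilon^j=(1+o(1))Q^{1/2}\varepsilon^{j+1}$, and
$\|\mathbf T\|\ll1$ on the orthogonal complement of all $\varepsilon^j$ in the
image of $e$.
\end{lemma}
\begin{proof}
At $x_0$ the image of $e$ lies in the isotypic part of the Steinberg
representation of $\GL_3(k)$. This occurs once in $\pi_{x_0}$. It occurs neither
in a character nor in a representation induced from a character of a maximal
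parabolic subgroup. By \cite{MW} the rest of the spectrum is induced from unitary
cuspidal representations. By \cite{Laf} its parameters $\sE'$ are tame and pure
of weight $0$. The eigenvalue of $\mathbf T$ is
$Q^{-1/2}\sum_x\overline{\lambda(x)}\tr_{\sE'}(x)$. By Deligne's theorem this is
bounded, unless $\sE'$ is geometrically isomorphic to $\sE$.
\end{proof}

\subsection{The construction}
For a complex $\sG$ on $B$ write $[\sG]=e\tr_\sG$. In what follows we restrict
these functions to a substack on which $\inst(N)$ is bounded, chosen large enough
for the finitely many sheaves involved. This is harmless, since $e$ preserves $N$
and $T_x$ changes $\inst(N)$ by at most one. The next lemma shows that such a
substack contains the support of $\varphi^j$ for all $k$.

\begin{lemma}\label{support}
A cusp form on $B(k)$ vanishes unless $\inst(M)\leq d+O(1)$. The same holds for
the stalks of a pure complex whose trace functions over all large fields are
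cuspidal.
\end{lemma}
\begin{proof}
Let $K\subset M$ be a subbundle, and let $y_1,y_2$ be the parabolic bundles
induced on $K$ and $M/K$. The group $\Ext^1(y_2,y_1)$ is dual to
$\Hom(K,(M/K)^+\otimes\Omega)$, where the sign $+$ allows simple poles along the
images of the lines $l_x$. If this group vanishes, then $y=y_1\oplus y_2$, and
the value of a cusp form at $y$ is a constant term, hence zero.

Over the open stack of pairs with $\Ext^1(y_2,y_1)=0$, the extensions
$0\to y_2\to y\to y_1\to0$ form a generalized vector bundle which is smooth over
$B$. The pull-back of a pure complex is pure and $\mathbb G_m$-equivariant. Its
restriction to the zero section equals its $*$-direct image
\cite[Lemma 0.3]{H}, and so is pure. If its trace functions vanish, it is zero.

Suppose now that $\Ext^1(y_2,y_1)\neq0$ for all $K$. Refine the
Harder--Narasimhan filtration to a flag $M_1\subset M_2\subset M$ whose quotients
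have degrees $a_1,a_2,a_3$ within $O(1)$ of the slopes. We may assume
$a_1-a_3>d+2g-2$. Let $d_2$ be the number of $x$ with $l_x\subset M_2$ and
$l_x\neq M_1$, and $d_3$ the number with $l_x\not\subset M_2$. There is no
nonzero map $M_1\to(M/M_2)\otimes\Omega(S)$. So $K=M_1$ gives
$a_1-a_2\leq d_2+2g-2$, and $K=M_2$ gives $a_2-a_3\leq d_3+2g-2$. Now add the two
inequalities.
\end{proof}

If $\sP$ is old, then $[\sP]=0$. If $\sP$ is new of weight $0$, then
$\|p_i\tr_\sP\|\ll Q^{-1/2}$ by (F2). So by (\ref{almost}) the functions $[\sP]$
of new sheaves are still orthonormal up to $o(1)$.

\begin{prop}\label{exact}
There are new simple perverse sheaves $\sA^j$ on $B^j$ with the following
properties.
\begin{enumerate}
\item For simple $\sP$ on $B^j$, all new constituents of $H\sP$ lie in perverse
degree $0$. If one of them has the form $\sP'\boxtimes\sE[1]$, then
$\sP\cong\sA^j$ and $\sP'\cong\sA^{j+1}$.
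\item The direct images of $\sA^j$ under the degeneracy maps vanish.
\item $H\sA^j\cong\sA^{j+1}\boxtimes\sE[1]$ and
$H^t\sA^{j+1}\cong\sA^j\boxtimes\sE^\vee[1]$.
\item $\sA^j$ has a Weil structure of weight $0$ over $\Fq$. For all large $k$,
whether or not $S$ splits over $k$, the trace functions of $\sA^j$ and
$\mathbb D\sA^j$ are multiples of $\varphi^j$ and $\overline{\varphi^j}$ of norm
$1+o(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We may assume that $\sP$ has weight $0$. Then $H\sP$ is pure of weight $0$,
and $\|[H\sP]\|\leq3+o(1)$ by Lemma \ref{spectrum}. Choose a sequence of fields
along which the arguments of all Frobenius eigenvalues on the multiplicity spaces
tend to zero. If $i$ is the largest degree of a new constituent, then
$\|[H\sP]\|\gg Q^{i/2}$ along this sequence. So $i\leq0$, and duality excludes
negative degrees.

Suppose that a new $\sP'\boxtimes\sE[1]$ occurs with multiplicity $m\geq1$. Along
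the same sequence $Q^{-1/2}|\langle\mathbf T[\sP],[\sP']\rangle|$ tends to $m$.
By Lemma \ref{spectrum} we have $m=1$, so that no subsequence is needed, and
\begin{equation}\label{parallel}
|\langle[\sP],\varepsilon^j\rangle|\to1,\qquad
|\langle[\sP'],\varepsilon^{j+1}\rangle|\to1 .
\end{equation}
In each degree at most one simple sheaf satisfies (\ref{parallel}).

It remains to find such a pair $\sP,\sP'$ for every $j$. In Lemma
\ref{projector} take $y\in B^{j-n}(k)$ with $\varphi(y)\neq0$, and let $y'$ vary.
This gives a complex on $B^j$ whose trace functions are multiples of $\varphi^j$.
They are nonzero over $k$, and hence over infinitely many extensions. So for one
of its constituents $\sP$ the product $\langle[\sP],\varepsilon^j\rangle$ does
not tend to zero. Then $[T_!\sP]=-\mathbf T[\sP]$ is unbounded. As $T_!\sP$ has
weights $\leq0$, it has a new constituent in positive degree. By (F2), $H\sP$ has
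a new constituent $\sP'\boxtimes\sE[1]$. This proves (1). Moreover
(\ref{parallel}) gives $\|[H\sA^j]\|=1+o(1)$. So $H\sA^j$ is the sum of
$\sA^{j+1}\boxtimes\sE[1]$ and an old complex.

(2) Let $\sG^j$ be the direct image of $\sA^j$ under a degeneracy map at $x$.
Then $\sG^{j+1}\boxtimes\sE[1]$ is a summand of $H\sG^j$. In level $S-x$ the
Hecke correspondence extends over $x$, so $H\sG^j$ extends to a complex which is
locally acyclic over $C$ at $x$. Hence inertia acts trivially on its nearby
cycles. As $\sE$ is ramified at $x$, this forces $\sG^{j+1}=0$.

By (2) the direct images of $H\sA^j$ vanish, so it has no old summand. This is
the first half of (3).

(4) By uniqueness $\sA^j$ is invariant under Frobenius, and tensoring with a line
bundle of degree one over $\Fq$ carries $\sA^j$ to $\sA^{j+3}$. Choose Weil
structures of weight $0$ compatible with the first isomorphism in (3), and let
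$f^j$ be the trace functions. Then $\mathbf Tf^j=(1+o(1))Q^{1/2}f^{j+1}$.

We first check that $f^j$ is square integrable for large $k$. Every component of
the tensor product $\sA^j\otimes\mathbb D\sA^j$ is irrelevant for this; it is
enough to use $\Av^n$. By the first half of (3), $T_!^n\sA^j$ is a sum of shifts
of $\sA^{j+n}$, and hence so is its summand $\Av^n\sA^j$. Its trace function is
therefore a multiple of $f^{j+n}$. By Lemma \ref{projector} it is also a nonzero
multiple of $\langle f^j,\varphi^j\rangle\varphi^{j+n}$. Over the large fields
which split $S$ this inner product is nonzero by (\ref{parallel}), so there
$f^{j+n}$ is a multiple of $\varphi^{j+n}$. By Lemma \ref{support} the stalks of
all $\sA^j$ vanish outside a substack of finite type. So $f^j$ has finite support
over every field.

Now let $k$ be any large field. The definition of $e$, the estimate
(\ref{almost}) and Lemma \ref{spectrum} remain valid, with $x_0$ any place in
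$S$. Let $\eta^j$ be the component of $f^j$ orthogonal to $\varphi^j$. By (2) it
is killed by all $p_i$, so $\|e\eta^j\|=(1+o(1))\|\eta^j\|$. Lemma
\ref{spectrum} gives $\|\eta^{j+1}\|\ll Q^{-1/2}\|\eta^j\|$. Since
$\|\eta^{j+3}\|=\|\eta^j\|$, we get $\eta^j=0$. By uniqueness again,
$\mathbb D\sA^j$ is the sheaf attached to the contragredient of $\pi$. This
proves (4). Finally, the two sides of the second isomorphism in (3) are pure and,
after a Tate twist, have the same trace functions.
\end{proof}

By Lemma \ref{support}, $\sA^j$ is an extension by zero from an open substack of
finite type. Together with (2) this gives
\begin{equation}\label{orth}
\RHom(\sA^j,\sG)=0\quad\text{for every old complex }\sG .
\end{equation}
From now on we mostly omit the index $j$.

\subsection{Statement of the vanishing theorem}
A \emph{test sheaf} is a complex $\theta$ on $\Bun^j$, in ordinary degrees
$\leq0$, which is extended by zero from an open substack of finite type and
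satisfies $\det_!\theta=0$ on the Picard scheme.

\begin{thm}\label{vanishing}
There is $c>0$ such that for every test sheaf $\theta$
$$H^i_c(B^j,\sA\otimes\mathbb D\sA\otimes\beta^*\theta)=0
\qquad\text{for } i>-cd .$$
\end{thm}

Without the condition on $\det_!\theta$ the top degree would be $0$.

\section{The sheaf $\sA$ is locally acyclic up to negligible sheaves}
\label{sec-acyclic}

\subsection{Negligible sheaves}
Define $\tB'$ like $\tB$, with planes instead of lines at $S'$. Let
$\Rad:D(\tB)\to D(\tB')$ be the composite of the Radon transforms at the points
of $S'$, normalized to preserve weights. It preserves old complexes, and modulo
these it is exact for the perverse $t$-structure \cite[Ch.~IV]{KW}. On functions
it commutes with $e$ and is an isometry on the image of $e$.

For $I\subset S'$, a point of $\tB$ defines a bundle $N^I\supset N$ of degree
$\deg N+|I|$, obtained by allowing poles along the lines at $I$. A point of
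$\tB'$ defines $N_I\subset N$ of degree $\deg N-|I|$, the sheaf of sections with
values in the planes at $I$. Let $Z_\tau\subset\tB$ be the closed substack where
$\inst(N^I)\geq\tau$ for some $I$. Define $Z'_\tau\subset\tB'$ in the same way
using $N_I$.

\begin{definition}
A simple perverse sheaf on $\tB$ or $\tF_N$ is \emph{$\tau$-negligible} if it is
old, or it is supported in $Z_\tau$, or the new constituents of its Radon
transform are supported in $Z'_\tau$. A complex is $\tau$-negligible if all its
constituents are.
\end{definition}

\begin{lemma}\label{stable}
Restriction to $\tF_N$ preserves $\tau$-negligible complexes, and $T_*$ sends
them to $(\tau-1)$-negligible complexes.
\end{lemma}
\begin{proof}
It suffices to treat simple sheaves. Both functors preserve old complexes and
commute with $\Rad$. The functor $T_*$ moves supports from $Z_\tau$ into
$Z_{\tau-1}$, and from $Z'_\tau$ into $Z'_{\tau-1}$. Finally, as $\Rad$ is exact
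modulo old sheaves, the third condition passes from a complex to its
constituents.
\end{proof}

\subsection{The boundary of the diagonal}
Let $Y$ be the stack of bundles with a complete flag at $x_0$. Then $\tB\to Y$
has fibre $(\bP^2)^{d-1}$, and both $M$ and $N$ are defined on $Y$. Fix
$\theta\in D^b_c(Y)$ and put $\theta^\vee=\cHom(\theta,\Ql)$. For a complex $\sG$
on a stack over $Y$, let $V(\sG)$ be the cone of
$$\theta^\vee\otimes\sG\longrightarrow\cHom(\theta,\sG),$$
where $\theta$ and $\theta^\vee$ are pulled back from $Y$. The formation of $V$
commutes with direct sums, with smooth pull-backs and proper direct images over
$Y$, and with exterior products. By the K\"unneth formula $V(\sG)=0$ if $\sG$ is
pulled back from a scheme $W$ under a smooth map to $W\times Y$.

\begin{prop}\label{acyclic}
There is $c_1>0$ such that, for every $\theta$, the complex $V(\sA)$ on $\tB$ is
$\tau$-negligible with $\tau=c_1d$.
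\end{prop}
\begin{proof}
By symmetry between $\pi$ and its contragredient we may treat $\mathbb D\sA$
instead. The locus $\inst(N)\geq\tau$ lies in $Z_\tau$, so we work over the open
set $\inst(N)<\tau$.

\emph{Step 1. Reduction to the diagonal.} Let $\cV\to\tB^j\times B^j$ classify,
over a pair $(y,y')$, nonzero maps $\gamma:M\to M'$ and
$\gamma^\sharp:M'\to M$, each up to a scalar, such that $\gamma\gamma^\sharp$ and
$\gamma^\sharp\gamma$ are one and the same scalar $\epsilon$. The map from $\cV$
is projective. Let $\iota:\cI\to\cV$ be the locally closed substack where
$\epsilon\neq0$ and $\gamma l=l'$. The direct image of $\iota_!\Ql$ has trace
function $|\mathrm{Isom}(y,y')|/(Q-1)$. Apply $\Av^n$ in the second variable. By
Lemma \ref{projector} and (F1), the result has the constituent
$\mathbb D\sA\boxtimes\sA$. (We ignore shifts and twists in this step.)

Now $\Av^n$ is a summand of $T_!^n$. So there are a constituent $\sP$ of
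$\iota_!\Ql$ and simple perverse sheaves $\sK_1,\dots,\sK_n$ on
$\Coh^{\underline1}$, such that $\mathbb D\sA\boxtimes\sA$ is a constituent of
$T_{\sK_n}\cdots T_{\sK_1}$ applied to the direct image of $\sP$. This complex is
pure, so $\mathbb D\sA\boxtimes\sA$ is a direct summand, over any open substack
of finite type. We apply $V$ with respect to the first variable. It commutes with
the $T_{\sK_i}$, which act on the second. Then we tensor with $\mathbb D\sA$ in
the second variable and take the $!$-direct image to $\tB$. As
$H^0_c(\sA\otimes\mathbb D\sA)\neq0$, we find that $V(\mathbb D\sA)$ is a summand
of
\begin{equation}\label{boundary}
(\cV\to\tB)_!\big(V(\sP)\otimes\sG(y')\big),\qquad
\sG=T^t_{\sK_1}\cdots T^t_{\sK_n}\mathbb D\sA .
\end{equation}
The complex $\sG$ is pure. Its trace functions arise from $\overline\varphi$ by
Hecke operators, so they are cuspidal. By Lemma \ref{support} only points with
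$\inst(M')\leq d+O(1)$ contribute. We will show that (\ref{boundary}) is
negligible.

\emph{Step 2. The complex $V(\sP)$ vanishes near a point of $\cV$, unless there
is a nonzero $\xi:M\to M\otimes\Omega(x_0)$ with}
\begin{equation}\label{higgs}
\gamma\xi=0,\qquad\xi\gamma^\sharp=0,\qquad\tr\xi=0 .
\end{equation}
Choose a smooth chart $W\to\cV$ through the point $w$, and let $z\in U$. Suppose
that near $(w,z)\in W\times C$ we have idempotents $u$ of $M$ and $u'$ of $M'$
with $\gamma u=u'\gamma$ and $u\gamma^\sharp=\gamma^\sharp u'$. For $z'$ near $z$
we can twist the summands $uM$ and $u'M'$ by $\cO(z'-z)$, and we get a new point
of $\cV$. This changes neither $\epsilon$ nor anything near $S$. At $z'=z$ the
derivative of the resulting point of $Y$ pairs with a cotangent vector $\xi$ to
give $\tr(\xi u)(z)$, up to a nonzero factor.

There are three sources of such idempotents. For local sections $m$ of $M$ and
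$\alpha$ of $M'^\vee$ with $\alpha(\gamma m)=1$, take $u=m\otimes\alpha\gamma$
and $u'=\gamma m\otimes\alpha$. There is a symmetric construction with
$\gamma^\sharp$. Finally we can take $u=u'=1$. A cotangent vector which kills all
the resulting tangent vectors, for almost all $z$, satisfies (\ref{higgs}).

Assume that there is no such $\xi\neq0$. Using several distinct points $z_i$ at
once, we get a map $a$ to $\cV$ from a neighbourhood of $(w,(z_i))$ in
$W\times C^r$, such that the induced map to $W\times Y$ is smooth. The map $a$ is
smooth as well, after shrinking, because it is smooth on the fibre over $(z_i)$.
By construction $a^*\iota_!\Ql$ is a pull-back from $W$. By (F2) so are the
constituents of $a^*\sP$. Hence $a^*V(\sP)=0$.

\emph{Step 3. A subbundle of large slope.} Let $\xi\neq0$ satisfy (\ref{higgs}).
Then $\epsilon=0$. Let $K_1$ be the saturation of the image of $\gamma^\sharp$
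and let $K_2=\ker\gamma$, so that $0\neq K_1\subset K_2\neq M$. Generically $\xi$
maps $M/K_1$ to $K_2$. We claim that one of $K_1,K_2$ is the kernel or the
saturated image of $\xi$. This is clear if $K_2$ has rank one or $K_1$ has rank
two. Otherwise $\xi$ acts on $K_2/K_1$ by $\tr\xi=0$. Then either $\xi$ kills
$K_2$, or its image lies between $K_1$ and $K_2$. This proves the claim, which is
special to rank three. Call the subbundle $K$. Since $\inst(M)\leq\tau+1$, we
have
\begin{equation}\label{slope}
\mu(K)\geq\mu(M)-O(\tau).
\end{equation}

Let $\gamma_0$ be $\gamma$ if $K=K_2$, and $\gamma^\sharp$ otherwise. Let $r$ be
its generic rank, and let $I\subset S'$ be the set of points at which it has rank
$r$. The map $\gamma_0$ induces an injection from a quotient bundle of rank $r$
to a subbundle of rank $r$. Since $\mu(M')=\mu(M)$ and $\inst(M')\leq d+O(1)$,
their degrees differ by at most $\frac23d+O(\tau)$. Therefore
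\begin{equation}\label{many}
|I|\geq d/3-O(\tau).
\end{equation}

\emph{Step 4. Invariance.} Let $\cV_0$ be obtained from $\cV$ by forgetting the
lines $l_x$ for $x\in S'$. The part of $\cV_0$ which concerns us is of finite
type. Stratify its boundary $\epsilon=0$ so that the degrees of $K_1$ and $K_2$
are constant, as well as the ranks of $\gamma$ and $\gamma^\sharp$ at the generic
point and at the points of $S$. By Steps 2 and 3 we only need to consider a
stratum $\Sigma$ with $K$ and $I$ satisfying (\ref{slope}) and (\ref{many}). We
claim that over $\Sigma$ the complex $V(\sP)$ is equivariant for the vector
groups
$$G_x=1+\Hom(M_x/K_x,K_x),\qquad x\in I,$$
acting on the lines $l_x$ only.

Suppose $\gamma_0=\gamma$. On a smooth neighbourhood in $\cV_0$ of a point of
$\Sigma$ we can write
$\gamma_x=\gamma_a\oplus\gamma_b:M_a\oplus M_b\to M'_a\oplus M'_b$, where
$\gamma_a$ is invertible of rank $r$ and $\gamma_b$ vanishes on $\Sigma$. Let
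$b\in\Hom(M_a,M_b)$ act on $l_x$ by $1+b$ and on $l'_x$ by
$1+\gamma_bb\gamma_a^{-1}$. This action fixes the bundles and the maps, and it
preserves $\cI$. Hence $\sP$ and $V(\sP)$ are equivariant. Over $\Sigma$ it is
the action of $G_x$. If $\gamma_0=\gamma^\sharp$, decompose $\gamma^\sharp_x$ in
the same way, and let $b\in\Hom(M_b,M_a)$ act by $1+b$ and
$1+\gamma_a^{-1}b\gamma_b$.

\emph{Step 5. Conclusion.} Suppose that $K$ has rank two. Then $G_x$ acts simply
transitively on $\bP(M_x)-\bP(K_x)$. So away from $\bP(K_x)$ an equivariant
complex agrees with a pull-back under the map forgetting $l_x$. It is therefore
built from an old complex and complexes supported on $l_x\subset K_x$, and the
latter are still equivariant at the other points of $I$. By induction, the
contribution of $\Sigma$ to (\ref{boundary}) is built from old complexes and from
complexes coming from the locus where $l_x\subset K_x$ for all $x\in I$. On this
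locus $K$ defines a subbundle of $N^I$ of slope at least $\mu(K)+|I|/2-1$. Thus
$$\inst(N^I)\geq|I|/6-O(\tau)\geq d/18-O(\tau).$$
This is at least $\tau$ if $c_1$ is small.

If $K$ has rank one, apply $\Rad$ first. Now $G_x$ acts simply transitively on
the planes not containing $K_x$. The same argument leads to the locus where $K_x$
lies in the chosen plane for all $x\in I$. There $K\cap N\subset N_I$, so
$\inst(N_I)\geq|I|/3-O(\tau)\geq\tau$.
\end{proof}

\subsection{A fibre on which $\sA$ is not negligible}
We keep $\tau=c_1d$. For a complex $\sG$ on $B$ put
$\rho_N\sG=\sG|_{\tF_N}[1-\dim\Bun]$. By (F3) this functor is left exact.

\begin{prop}\label{fibre}
There is $c_2>0$ such that in every degree there is a bundle $N$ over $\Fbar$
with $\inst(N)\geq c_2d$, for which $\pH^0(\rho_N\sA)$ is not
$\frac\tau2$-negligible.
\end{prop}
\begin{proof}
First we show that the other perverse cohomology sheaves are always negligible.
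The locus in $Y$ where the bundle is isomorphic to $N$ is smooth and locally
closed, say of codimension $b$. Let $i$ denote its inclusion, and also that of
its preimage in $\tB$. Proposition \ref{acyclic} for $\theta=i_!\Ql$ shows that
$i^*\sA[-b]\to i^!\sA[b]$ has negligible cone. The functor $i^*[-b]$ is left
exact and $i^![b]$ is right exact, which gives the assertion.

Let $R=\lceil2c_2d\rceil$. Suppose that $\sA|_{\tF_N}$ is
$\frac\tau2$-negligible for all $N$ of the given degree with
$R/2\leq\inst(N)\leq12R$. By noetherian induction and generic base change, the
constituents $\sP$ of these complexes are bounded in number and belong to
finitely many algebraic families. They lie in perverse degrees at most
$\dim\Aut N+1=O(R)$, so their weights are at most $O(R)$. For $N$ defined over
$k$ it follows that $\|\tr_\sP\|\ll Q^{O(R)}$, uniformly in $N$, where we use the
counting measure on $\tF_N(k)$. The same bound holds for the new constituents of
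$\Rad\sP$.

Let $f$ be the trace function of $\sA$ on $\tF_N(k)$. We expand
$\|ef\|^2=\langle ef,f\rangle$ according to the constituents. Old ones contribute
nothing. For those of the third kind we use
$\langle ef,\tr_\sP\rangle=\langle\Rad ef,\tr_{\Rad\sP}\rangle$. This gives
$$\|ef\|^2\ll Q^{O(R)}\big(\|ef|_{Z_{\tau/2}}\|
+\|(\Rad ef)|_{Z'_{\tau/2}}\|\big).$$
Now $e\varphi$ and $\Rad e\varphi$ are factorizable vectors of $\pi_k$. They are
fixed by the principal congruence subgroups attached to each $N^I$ and each
$N_I$, respectively. So Proposition \ref{mass}(1) bounds the right side by
$Q^{O(R)-\tau/4}$. Summing over $N$ we get
$$\nu_{e\varphi}(R/2\leq\inst\leq12R)\ll Q^{O(R)-\tau/4}.$$
If $c_2$ is small compared with $c_1$, this contradicts Proposition
\ref{mass}(2).
\end{proof}

\section{Test sheaves in the cusp}\label{sec-test}

This section does not involve $\pi$. Its result is a cohomological form of the
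equidistribution of large horospheres.

\begin{prop}\label{test}
For a test sheaf $\theta$, the stalk of $\theta^\vee=\cHom(\theta,\Ql)$ at $M$
lies in degrees $\geq\inst(M)/4-O(1)$.
\end{prop}

Let $\mathcal D_w$ be the class of complexes $\Theta$, on any component of
$\Bun$, with $\Theta[\dim\Bun]\in\pD^{\geq w}$ and $\det_*\Theta=0$. Their stalks
lie in degrees $\geq w$, and $\theta^\vee\in\mathcal D_0$. Fix a point $z\in C$,
which we may assume rational, and $r\in\{1,2\}$. Consider the stack of
$M\subset\widetilde M\subset M(z)$ with $\widetilde M/M$ of length $r$. Its
projections $p$ and $\tilde p$ to $M$ and $\widetilde M$ are $\bP^2$-bundles. Put
$H_r=p_*\tilde p^*$.

\begin{lemma}\label{gap}
The functor $H_r$ maps $\mathcal D_w$ to $\mathcal D_{w+1}$.
\end{lemma}
\begin{proof}
It is left exact, and $\det_*H_r\Theta=0$ by the projective bundle formula. Let
$\sG=\pH^w(H_r\Theta[\dim\Bun])$. By \cite[4.2.6]{BBD}, $p^*\sG[2]$ is a
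subobject of $\tilde p^*\pH^w(\Theta[\dim\Bun])[2]$. So it is a pull-back under
$\tilde p$. Hence $\tr_\sG$ takes the same value on any two bundles with a common
$\widetilde M$. Two bundles with the same determinant are isomorphic on $C-z$,
and since the building at $z$ is connected, they are joined by a chain of such
steps. So $\tr_\sG$ factors through $\det$, over every field. The map $\det$ is
smooth with connected fibres and has a section. By (F1) and (F2), $\sG$ has
finite length and its constituents are pull-backs from $\Pic$. A simple subobject
would give a nonzero map from such a pull-back to a shift of $H_r\Theta$. This
contradicts $\det_*H_r\Theta=0$, so $\sG=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
For a subbundle $K\subset M$ call $\mu_{\min}(K)-\mu_{\max}(M/K)$ its gap. If $M$
is unstable, some $K$ has gap at least $\inst(M)/2$. So it suffices to prove the
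following, by induction on $m$ and for all $w$ at once: \emph{if
$\Theta\in\mathcal D_w$ and $M$ has a subbundle $K$ of rank $r$ with gap at least
$2g+2m$, then $\Theta_M$ lies in degrees $\geq w+m$.}

This is clear for $m=0$. For $m\geq1$ we have $M=K\oplus K'$. Put
$M_0=K(-z)\oplus K'$. The plane $p^{-1}(M_0)$ contains the point $M$. Let $X$ be
its complement. We have a triangle
$$\mathbf R\Gamma_c(X,\Theta)\to(H_r\Theta)_{M_0}\to\Theta_M\to .$$
By Lemma \ref{gap} and induction, the middle term lies in degrees $\geq w+m$.
Every bundle in $X$ has a subbundle of rank $r$ with gap at least $2g+2m-2$. So
$\Theta|_X$ lies in degrees $\geq w+m-1$. The group
$\Hom(K',K(-z))\subset\Aut M_0$ surjects onto its fibre at $z$. Its orbits in $X$
are therefore the fibres of the $\bA^1$-bundle $X\to\bP^1$ given by projection
from $M$, and $\Theta$ is constant along them. Hence the first term lies in
degrees $\geq w+m+1$, and the claim follows.
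\end{proof}

\section{Proof of the vanishing theorem}\label{sec-proof}

We need one more estimate for perverse degrees. For a complex $\sG$ on $B$ let
$w(\sG,M)$ be the largest $w$ with $\sG|_{F_M}[-\dim\Bun]\in\pD^{\geq w}$.

\begin{lemma}\label{loss}
We have $w(T_*\sG,M)\geq\min w(\sG,M')-O(1)$, where $M'\subset M$ runs over the
subsheaves of colength one. Likewise $\rho_N\sG$ lies in perverse degrees
$\geq\min w(\sG,M)-O(1)$, where $M$ runs over the bundles containing $N$ with
colength one.
\end{lemma}
\begin{proof}
Write $T_*=T_\sK$. By proper base change, $T_*\sG|_{F_M}$ is a direct image from
$h_b^{-1}(F_M)$, under a map with fibres of dimension three. So it suffices to
bound the perverse degrees of $h_s^*\sG\otimes\quot^*\sK$ on $h_b^{-1}(F_M)$. By
(F3) we may fix $M'$. If $M/M'$ is supported at $x\in S$, we may also fix the two
lines at $x$. What remains is $F_{M'}$ or a smooth subvariety of codimension two
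in it. On this variety $\quot^*\sK$ is constant and lies in degrees $\geq0$. The
first claim follows from (F3). For the second claim, fix the flag at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Put $\sG_0=\cHom(\beta^*\theta,\sA)$ and $\sG_m=T_*^m\sG_0$. The group in the
theorem is dual to $\Ext^{-i}(\sA,\sG_0)$. By adjunction and Proposition
\ref{exact}(3),
$$\RHom(\sA,T_*\sG)\cong
\RHom\big(\sA\otimes\mathbf R\Gamma_c(U,\sE^\vee\otimes\sE)[1],\sG\big).$$
Since $H^2_c(U,\sE^\vee\otimes\sE)\neq0$, the group $\Ext^i(\sA,\sG_0)$ is a
summand of $\Ext^{i-m}(\sA,\sG_m)$. In view of (\ref{orth}) the theorem follows
from the next statement.

\medskip
\noindent\textbf{Claim.} \emph{There is $c_3>0$ such that for $m\leq c_3d$ all
new constituents of $\sG_m$ lie in perverse degrees $\geq0$.}
\medskip

This holds for $m=0$, because $\theta$ lies in degrees $\leq0$. Assume it for
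$m-1$. By Proposition \ref{exact}(1) and (F2), the new constituents of $\sG_m$
lie in degrees $\geq-1$, and those in degree $-1$ are isomorphic to $\sA$.
Suppose that there is one. Take $N$ as in Proposition \ref{fibre}. On a large
open substack of finite type, $\pH^{-1}(\sG_m)$ has a subobject which is an
extension of $\sA$ by an old sheaf. The functor $\rho_N$ is left exact and
preserves old complexes. So up to old constituents $\pH^0(\rho_N\sA)$ is a
subobject of $\pH^{-1}(\rho_N\sG_m)$. In particular, the latter is not
$\frac\tau2$-negligible.

On the other hand consider the map
$$T_*^m(\beta^*\theta^\vee\otimes\sA)\longrightarrow\sG_m .$$
By Proposition \ref{acyclic} and Lemma \ref{stable}, $\rho_N$ of its cone is
$\frac\tau2$-negligible if $m\leq\tau/2$. Since $w(\sA,M)\geq0$, Proposition
\ref{test} gives $w(\beta^*\theta^\vee\otimes\sA,M)\geq\inst(M)/4-O(1)$. By Lemma
\ref{loss}, $\rho_N$ of the source lies in perverse degrees
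$\geq c_2d/4-O(m)$, which is positive if $c_3$ is small. So
$\pH^{-1}(\rho_N\sG_m)$ is $\frac\tau2$-negligible, a contradiction.
\end{proof}

\section{A bound for Betti numbers}\label{sec-betti}

Theorem \ref{vanishing} controls the limit $Q\to\infty$. To return to $\Fq$ we
need a bound, exponential in $d$, for the number of Frobenius eigenvalues
involved. We obtain it for the sum in Lemma \ref{projector}.

Choose a finite map $t:C\to\bP^1$ of degree $b\leq g+1$ over $\Fq$, and put
$U^\circ=t^{-1}(\bA^1-t(S))$. Choose $n=O(d)$ divisible by three and satisfying
the hypothesis of Lemma \ref{projector}, and a line bundle $L$ of degree $n/3$
over $\Fq$. The prime $\ell$ has been arbitrary so far; we take $\ell>n$. For
$M\in\Bun^j(\Fq)$ let $\Gamma_M$ be the variety of pairs $(\gamma,l)$, where
$\gamma:M\to M\otimes L$ is an isomorphism outside $U^\circ$ and
$\gamma l=l\otimes L$. It carries the pull-back of $\cL^n$ under
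$\gamma\mapsto\operatorname{coker}\gamma$.

\begin{prop}\label{betti}
If $\inst(M)\leq d$, then $\dim H^*_c(\Gamma_M,\cL^n)\leq2^{O(d)}$.
\end{prop}
\begin{proof}
We work over $\Fbar$. Call an affine scheme \emph{small} if it is given by $O(d)$
equations of degree $O(1)$ in $O(d)$ variables. Its total compactly supported
Betti number is at most $2^{O(d)}$. Indeed, by \cite[\S1.1]{WZ} this number is
less than $3(24D+12)^m$ for equations of degree at most $D$ in $m$ variables.

\emph{Step 1. Charts.} Let $\mathcal Q$ be the Quot scheme of quotients of
$M\otimes L$ of length $n$ supported in $U^\circ$. It is smooth over the stack of
torsion sheaves, so $\cL^n$ is a shifted perverse sheaf on it. The sections of
$M\otimes L$ over $t^{-1}(\bA^1)$ form a free $\Fbar[t]$-module $\Lambda$ of rank
$3b$. Choose a basis $(v_i)$ which splits $t_*(M\otimes L)$, and likewise for
$M$. Generators of the ring of $t^{-1}(\bA^1)$ then act on $\Lambda$ by $O(1)$
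matrices $m_\alpha$ of degree $O(d)$. The maps $\gamma$ form a linear space of
matrices of degree $O(d)$.

For $n=\sum n_i$ consider the open subset of $\mathcal Q$ where the $t^av_i$ with
$a<n_i$ form a basis of the quotient. There the kernel has a unique basis of the
form $t^{n_i}v_i-(\text{a combination of these monomials})$. It is given by a
matrix $h$ with $3bn$ free coefficients. The conditions on $h$ are that $h(z)$ is
invertible for the finite $z\in t(S)$, and that $m_\alpha h=hm'_\alpha$ for some
polynomial matrices $m'_\alpha$. These are unique and of degree $O(d)$. So the
chart is small.

Stratify $\Gamma_M$ by the degrees $n_i$ in the Hermite normal form of the image
of $\gamma$, and by the Schubert cells of $l$. There are $2^{O(d)}$ strata. Each
is cut out of the product of a chart with $\bA^{O(d)}$ by $O(d)$ equations of
degree at most two. They say that $h$ is triangular, that $\gamma=hu$ and
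$uu'=1$, and that the $l_x$ are eigenlines of $\gamma$.

\emph{Step 2. Reduction to Euler characteristics.} By excision and
Mayer--Vietoris we may replace a stratum by the $2^{O(d)}$ open sets on which
some of its equations are inverted. These are small, and $\cL^n$ is a shifted
perverse sheaf on them. For a perverse sheaf $\sG$ on an affine space, Artin's
vanishing theorem and Deligne's weak Lefschetz theorem \cite{K1} give
$$\dim H^*_c(\sG)\leq|\chi_c(\sG)|+2\dim H^*_c(\sG|_X)$$
for a general affine hyperplane $X$, and $\sG|_X[-1]$ is again perverse. So it
suffices to bound $\chi_c(X,\cL^n)$ for small $X$ mapping to a chart by a
coordinate projection.

\emph{Step 3. Reduction to constant coefficients.} By Deligne's theorem
\cite[\S2]{Il}, two complexes with finite coefficients on a proper variety have
the same Euler characteristic if their classes in the Grothendieck group agree
\'etale locally. Reduce $\sE^\vee$ modulo $\ell$ and extend it by zero to $C$.
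Since the monodromy is unipotent, this sheaf is \'etale locally on $C$ an
iterated extension of three copies of the constant sheaf of $U^\circ$. Laumon's
construction is \'etale local on $C$, and $S_n$-invariants are exact as $\ell>n$.
Apply the theorem to a compactification of $X$ which maps to the projective Quot
scheme. It shows that $\chi_c(X,\cL^n)$ does not change if we replace $\sE^\vee$
by the trivial local system of rank three.

For the trivial local system, $\cL^n$ is the direct image of the constant sheaf
from the stack of torsion sheaves with a filtration in three steps \cite{Lau}.
Such a filtration amounts to two more submodules of $\Lambda$. Writing these in
Hermite normal form, we stratify the total space over $X$ into $2^{O(d)}$ small
pieces. This gives the bound.
\end{proof}

\section{The vanishing theorem implies equidistribution}

For $M\in\Bun^j(k)$ put
$$D_k(M)=\frac{\nu_{\pi_k}(M)}{\nu(M)}
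=\vol(\Bun^j(k))\sum_l\frac{|\varphi(M,l)|^2}{\|\varphi^j\|^2}.$$
Here $k$ is any finite extension of $\Fq$. By Siegel's formula
$$\vol(\Bun^j(k))=\frac{|\Pic^0(k)|}{Q-1}\,Q^{8(g-1)}
\zeta_{C_k}(2)\zeta_{C_k}(3).$$

\begin{prop}\label{large}
There is $c_4>0$ such that $D_k(M)-1\ll Q^{-c_4d/2}$, uniformly for
$\inst(M)\leq c_4d$.
\end{prop}
\begin{proof}
Let $M_1,M_2$ have the same determinant and instability at most $R=c_4d$. Choose
a line bundle $L_0$ of degree $\mu(M_1)-O(R)$ such that both
$M_i\otimes L_0^{-1}$ are globally generated. Two general sections are everywhere
independent. So for large $k$ both bundles are extensions of the same line bundle
by $L_0^{\oplus2}$. The line through the two extension classes defines a map
$f:\bA^1\to\Bun^j$. All bundles in its image have instability $O(R)$, so the
fibres of $f$ have dimension $O(R)$.

Let $\mathsf L_\psi$ be a nontrivial Artin--Schreier sheaf on $\bA^1$. As
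$\det\circ f$ is constant, $f_!\mathsf L_\psi$ becomes a test sheaf after a shift
by $O(R)$. Theorem \ref{vanishing} and Deligne's theorem give
$$\sum_{a\in k}\psi(a)\sum_l\tr_\sA(f(a),l)\tr_{\mathbb D\sA}(f(a),l)
\ll Q^{-cd/2+O(R)}.$$
The bound is uniform, since $f$ and $\psi$ vary in a family of finite type. By
Fourier inversion and Proposition \ref{exact}(4),
$$D_k(M_1)-D_k(M_2)\ll Q^{-cd/2+O(R)}.$$
Each fibre of $\det$ has measure $1/|\Pic^0(k)|$ for both $\nu$ and
$\nu_{\pi_k}$. By Proposition \ref{mass}(1) and (\ref{tail}), the locus
$\inst>R$ has measure $\ll Q^{-R+O(1)}$ for both. So the $\nu$-average of $D_k$
over the rest of the fibre differs from $1$ by $\ll Q^{-R+O(1)}$. Now take $c_4$
small.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $M\in\Bun^j(\Fq)$ with $\inst(M)\leq c_4d$, and let $k={\mathbb F}_{q^r}$. We
use the notation of Section \ref{sec-betti}. Let $t_r$ be the trace of
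$\mathrm{Frob}_k$ on $\mathbf R\Gamma_c(\Gamma_M,\cL^n)$. Let $\omega$, of
absolute value one, be the scalar by which tensoring with $L$ acts on the newform
over $\Fq$. Lemma \ref{projector} gives
$$t_r\vol(\Bun^j(k))=Q^{2n}P_k\,\omega^rD_k(M).$$
We clear the denominator of the volume with
$\Delta_r=(1-Q^{-1})^2(1-Q^{-2})^2(1-Q^{-3})$. By Proposition \ref{betti} the
sequence
$$\Phi_r=\Delta_rP_k\,(D_k(M)-1)$$
then has the form $\sum_i\pm\alpha_i^r$ for all $r\geq1$, with at most $2^{O(d)}$
terms. By Proposition \ref{large}, $\Phi_r\ll q^{-rc_4d/2}$ as $r\to\infty$. So
after cancelling equal terms of opposite sign we have
$|\alpha_i|\leq q^{-c_4d/2}$ for all $i$. Hence
$|\Phi_1|\leq2^{O(d)}q^{-c_4d/2}$.

The number $P_{\Fq}$ is a product of $O(d)$ factors, each of absolute value at
least $1-q^{-1/2}$. Therefore
$$|D_{\Fq}(M)-1|\leq2^{O(d)}q^{-c_4d/2}\leq q^{-c_4d/4}$$
if $q$ is large in terms of $g$. This is the second assertion of the theorem.
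Both $\nu$ and $\nu_\pi$ have total mass one, so together with (\ref{tail}) it
gives
$$\sum_M|\nu_\pi(M)-\nu(M)|\leq2q^{-c_4d/4}+2q^{-c_4d+O(1)}.$$
Thus we may take $\delta=c_4/5$.
\end{proof}

\end{document}
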